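\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bbc{{\mathbb C}}
\def\bbg{{\mathbb G}}
\def\bbp{{\mathbb P}}
\def\bbq{{\mathbb Q}}
\def\bbz{{\mathbb Z}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Brauer Groups and Sasaki-Einstein Manifolds]{Brauer Groups, Fano Fibrations, and the Torsion of Sasaki-Einstein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

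\keywords{Sasaki-Einstein metrics, torsion in homology, Brauer group, log Fano pair, join construction}

\begin{abstract}
We give a topological obstruction to Sasaki-Einstein metrics that applies in every odd dimension at least five. If $M^{2n+1}$ is a simply connected compact Sasaki-Einstein manifold, then, after multiplication by a constant depending only on $n$, the torsion subgroup of $H_2(M,\bbz)$ is generated by $n(n-1)$ elements. For $n=2$ this follows from a theorem of Koll\'ar. We deduce the result from a uniform bound for the Brauer groups of log Fano pairs. Using the join construction we then exhibit, in every odd dimension at least seven, simply connected spin Sasaki manifolds that admit positive scalar curvature but no Sasaki-Einstein metric.
\end{abstract}

\maketitle

\section{Introduction}

There are now many ways to construct Sasaki-Einstein (SE) metrics, and the manifolds that carry them have a rich homology. Boyer and T{\o}nnesen-Friedman \cite{BTF13} applied Hamiltonian 2-forms to the join construction of \cite{BG00,BGO07} and computed the cohomology of the resulting SE manifolds. In dimension $7$ they found torsion groups such as $\bbz_{w_1+w_2}^k\times\bbz_{w_1w_2}$ in $H^4$. Links of singularities give SE metrics on all homotopy spheres of odd dimension at least five that bound parallelizable manifolds \cite{LST22}, and on connected sums of $S^3\times S^4$ \cite{JKPW26}. The present paper concerns the opposite question: which torsion groups \emph{cannot} occur?

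Earlier, Koll\'ar \cite{Kol05} found a strong restriction in dimension $5$. If $M^5$ is positive Sasakian and $H_1(M,\bbz)=0$, then $\Tors H_2(M,\bbz)$ is one of
$$\bbz_m^2,\quad \bbz_5^4,\quad \bbz_4^4,\quad \bbz_3^4,\quad \bbz_3^6,\quad \bbz_3^8,\quad \bbz_2^{2g}.$$
Here $\bbz_m=\bbz/m\bbz$, and a Sasakian structure is \emph{positive} if its basic first Chern class is positive, as it is for every SE structure. So the order and the number of generators are both unbounded, but $60\cdot\Tors H_2$ is always generated by two elements. Koll\'ar's proof rests on the geometry of curves on log del Pezzo surfaces. In higher dimensions the fundamental group is constrained by the Jordan property \cite{PS16,BFMS22}, but we know of no previous restriction on the homology groups of simply connected SE manifolds that involves torsion. We show that Koll\'ar's phenomenon occurs in all dimensions.

\begin{theorem}\label{main}
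For each $n\geq 2$ there is a positive integer $c(n)$ with the following property. Let $M$ be a compact manifold of dimension $2n+1$ that admits a Sasaki-Einstein metric or, more generally, a positive Sasakian structure. If $H_1(M,\bbz)=0$, then the group
$$c(n)\cdot \Tors H_2(M,\bbz)$$
is generated by $n(n-1)$ elements. Without the assumption on $H_1$ it is generated by $n(n+1)$ elements.
\end{theorem}

For instance, for all but finitely many primes $p$ there is no simply connected SE 7-manifold whose second homology contains $\bbz_p^7$. The obstruction is independent of those coming from Sasakian geometry, spin structures and scalar curvature.

\begin{corollary}\label{nonex}
In every odd dimension at least $7$ there are infinitely many homotopy types of compact simply connected spin manifolds that admit a Sasakian structure and a metric of positive scalar curvature, but no positive Sasakian structure. In particular, they admit no Sasaki-Einstein metric.
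\end{corollary}

As in dimension $5$, one can bound neither the exponent of $\Tors H_2$ nor its number of generators. Moreover, Theorem \ref{main} has no analogue for $H_3$.

\begin{proposition}\label{exist}
In every odd dimension at least $7$ there are simply connected compact SE manifolds with $\Tors H_2=\bbz_m^2$ for every $m\geq 4$ prime to $3$, and with $\Tors H_2=\bbz_2^{2g}$ for infinitely many $g$. For every prime $p$ there is a 2-connected SE 7-manifold with $H_3=\bbz_p^p$.
\end{proposition}

Theorem \ref{main} comes from a statement about Fano varieties. Let $X$ be a normal complex projective variety and $R=\sum(1-\frac1{m_D})D$ a divisor with $m_D\in\bbz^+$. Let $\Br(X,R)$ be the group of Brauer classes of the function field of $X$ whose residue along each prime divisor $D\subset X$ is killed by $m_D$. For $R=0$ this is the Brauer group of the smooth locus.

\begin{theorem}\label{brauer}
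For each $n$ there is a positive integer $c$ such that, if $(X,R)$ is a klt pair of dimension $n$ as above with $-(K_X+R)$ ample, then every finite subgroup of $c\cdot\Br(X,R)$ is generated by $n(n-1)$ elements.
\end{theorem}

These pairs form an unbounded family, and quadratic growth in $n$ is unavoidable (Example \ref{toric}). Our constants come from Birkar's theorems \cite{Bir19,Bir21} and are not explicit. We do not determine the optimal number of generators in Theorem \ref{main} when $n\geq 3$.

The idea of the proof is to fiber a birational model of $X$ so that the generic fiber lies in a bounded family, while no control is lost over the ramification of the Brauer classes. A class then has a part on the fiber, a part given by cyclic covers of the base, and a part on the base, and we bound these in turn. The passage to a bounded fiber by means of complements follows the strategy of \cite{Bir19}. Lemma \ref{stein} is a version of a theorem of Birkar and Qu \cite{BQ25}, from whom we take the idea of using a toroidal model; we prove it directly.

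The plan of the paper is the following. Section 2 reviews residues and the results that we quote. In Section 3 we construct the fibration and study its base, its generic fiber and its special fibers. Section 4 proves Theorem \ref{brauer}. In Section 5 we turn to Sasaki manifolds and prove Theorem \ref{main}, Corollary \ref{nonex} and Proposition \ref{exist}.

\section{Brauer Groups and Log Fano Pairs}

We use the standard language of pairs \cite{Kol13}, and write $A_{X,B}(w)$ for the log discrepancy of a divisorial valuation $w$. A variety $X$ is of \emph{Fano type} if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. A quantity is \emph{bounded} if it is bounded in terms of the dimension $n$ and of an auxiliary positive integer $a$ introduced below.

The \emph{rank} of a torsion Abelian group is the supremum of the minimal numbers of generators of its finite subgroups. We write $G\preceq r$ if $cG$ has rank at most $r$ for some bounded positive integer $c$. This relation passes to subgroups and quotients. If $G$ is an extension of $G''\preceq r''$ by $G'\preceq r'$, then $G\preceq r'+r''$, with the product of the two constants.

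\subsection{Residues}
All fields contain $\bbc$, and we trivialize Tate twists. For a field $K$ put $H^1(K)=H^1(K,\bbq/\bbz)$. A divisorial valuation $D$ of a function field $K$, with residue field $\bbc(D)$, has residue maps
$$\partial_D:\Br K\to H^1(\bbc(D)),\qquad \partial_D:H^1(K)\to\bbq/\bbz.$$
A class with zero residue is \emph{unramified} along $D$. We need the following facts \cite{CTS21}.

\begin{itemize}
\item[(R1)] If $w$ extends $D$ to a larger field with ramification index $e=e(w/D)$, then $\partial_w$ of a pullback is $e$ times the pullback of $\partial_D$.
\item[(R2)] On a smooth variety $U$, the groups $\Br U$ and $H^1(U,\bbq/\bbz)$ consist of the classes unramified along all prime divisors. If $D\subset U$ is a smooth divisor and $\alpha\in\Br(U\setminus D)$, then $\partial_D\alpha\in H^1(D,\bbq/\bbz)$.
\item[(R3)] Let $L/k$ be finitely generated, and let $k'$ be the algebraic closure of $k$ in $L$. Then $H^1(k')$ injects into $H^1(L)$ as the kernel of $H^1(L)\to H^1(L\cdot\bar k)$. The kernel of $H^1(k)\to H^1(L)$ is killed by $[k':k]$.
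\end{itemize}

For $\chi\in H^1(K)$ and $u\in K^*$ the cyclic algebra $(\chi,u)$ has residue $\pm\ord_D(u)\chi$ along any $D$ where $\chi$ is unramified.

\subsection{Limit Fano Pairs}
The induction requires a slightly larger class of pairs. Let $X$ be normal and projective with function field $K$. Let $R=\sum(1-\frac1{m_D})D$, where now $m_D\in\bbz^+\cup\{\infty\}$ and almost all $m_D$ equal $1$. We call $(X,R)$ a \emph{limit Fano pair} if for every $0<\epsilon<1$ there is a $\bbq$-divisor $\Delta\geq(1-\epsilon)R$ such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample. Define
$$\Br(X,R;a)=\{\alpha\in\Br K:\ (am_D)!\,\partial_D\alpha=0\text{ whenever }m_D<\infty\}.$$
A finite extension $K'/K$ has \emph{type $(R,a)$} if $[K':K]\leq a$ and $e(D'/D)\leq m_D$ for all valuations $D'$ of $K'$ over prime divisors $D\subset X$. For such an extension we put
$$H^1(K',R;a)=\{\chi\in H^1(K'):\ (am_D)!\,\partial_{D'}\chi=0\text{ whenever }m_D<\infty\}.$$

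On a $\bbq$-factorial variety of Fano type one can run the minimal model program (MMP) for any divisor \cite[Corollary 1.3.2]{BCHM}, and its steps preserve Fano type \cite[Lemma 2.8]{PS09}. We also use two theorems of Birkar.

\begin{theorem}[{\cite[Theorem 1.7]{Bir19}}]\label{compl}
There is $N=N(n)$ such that, if $X$ is of Fano type of dimension $n$, $R$ has coefficients as above, $(X,R)$ is lc and $-(K_X+R)$ is nef, then there is $B\geq R$ with $(X,B)$ lc and $N(K_X+B)\sim 0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Bir21}}]\label{bab}
For fixed $d$ and $\epsilon>0$ the $\epsilon$-lc Fano varieties of dimension $d$ form a bounded family.
\end{theorem}

\subsection{Logarithmic Forms}
For a smooth complex variety $U$, let $q_i(U)$ be the dimension of the space of $i$-forms with logarithmic poles on a simple normal crossing (snc) compactification. This is the dimension of the Hodge piece $F^iH^i(U,\bbc)$ \cite{Del71}. In particular $b_1(U)\leq 2q_1(U)$. The next lemma is a consequence of the work of Campana and P\u{a}un.

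\begin{lemma}\label{forms}
Let $(F,B)$ be a projective lc pair of dimension $d$ with $K_F+B\equiv0$, and let $U=F^{sm}\setminus\lfloor B\rfloor$. Then $q_i(U)\leq\binom di$.
\end{lemma}

\begin{proof}
Let $\mu:\tilde F\to F$ be a log resolution. Let $\tilde B$ be the strict transform of $B$ plus the reduced exceptional divisor, and put $\Sigma=\lfloor\tilde B\rfloor$. Since $\tilde F\setminus\Sigma$ is an open subset of $U$, it suffices to bound the sections of $\mathcal E=\Omega^i_{\tilde F}(\log\Sigma)$.

The divisor $K_{\tilde F}+\tilde B$ is numerically equivalent to an effective exceptional divisor. By \cite[Theorem 1.3]{CP19}, every quotient of a tensor power of the orbifold cotangent bundle of $(\tilde F,\tilde B)$ therefore has nonnegative degree on every movable class. Take the class $\gamma=(\mu^*H)^{d-1}$ with $H$ ample. The orbifold cotangent bundle has degree $0$ on $\gamma$, and it contains the pullback of $\Omega^1_{\tilde F}(\log\Sigma)$. So every line subsheaf of an exterior power of $\mathcal E$ has degree at most $0$ on $\gamma$.

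Let $s_1,\dots,s_r$ be a maximal set of generically independent sections of $\mathcal E$, so that $r\leq\binom di$. Any section is $\sum g_js_j$ with rational functions $g_j$, and each $g_j\,s_1\wedge\dots\wedge s_r$ is regular. If some $g_j$ were not constant, then $s_1\wedge\dots\wedge s_r$ would vanish along a non-exceptional polar divisor of $g_j$. This would give a line subsheaf of positive degree. Hence $h^0(\mathcal E)=r$.
\end{proof}

\section{The Fibration Construction}

Throughout this section $(X,R)$ is a limit Fano pair of dimension $n\geq1$, and $N=N(n)$ is as in Theorem \ref{compl}.

\subsection{A Model with Bounded Fibers}

\begin{proposition}\label{model}
There are a birational model $Y$ of $X$, a boundary $B=\sum b_DD$ on $Y$, and a contraction $f:Y\to Z$ with $\dim Z<n$, such that:
\begin{enumerate}
\item $Y$ is $\bbq$-factorial of Fano type, $(Y,B)$ is lc, and $N(K_Y+B)\sim0$.
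\item $Y$ is $\frac1N$-lc and $-K_Y$ is $f$-ample.
\item Every prime divisor $D\subset Y$ with $b_D<1$ is the transform of a divisor on $X$, and $1-\frac1{m_D}\leq b_D$. In particular $m_D\leq N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Adding a general ample divisor to $\Delta$, we find for each $\epsilon$ a klt pair $(X,\Delta_\epsilon)$ with $\Delta_\epsilon\geq(1-\epsilon)R$ and $K_X+\Delta_\epsilon\sim_\bbq0$. Let $X_1$ be a small $\bbq$-factorialization of $X$. It is of Fano type, and $-(K_{X_1}+R)$ is pseudoeffective. Run the MMP for this divisor to reach $X_2$, on which it is nef. All steps are crepant for the pairs with boundary $\Delta_\epsilon$. Hence $(X_2,(1-\epsilon)R)$ is klt for every $\epsilon$, and $(X_2,R)$ is lc. Theorem \ref{compl} gives $B\geq R$ on $X_2$.

Since $X_2$ is klt, only finitely many divisors $E$ have $A_{X_2,0}(E)<\frac1N$. Let $X_3\to X_2$ be a $\bbq$-factorial model extracting exactly these \cite[Corollary 1.4.3]{BCHM}. Then $X_3$ is $\frac1N$-lc and of Fano type. For an extracted divisor, $A_{X_2,B}(E)$ is a nonnegative multiple of $\frac1N$ that is less than $\frac1N$, so it vanishes. Thus $E$ has coefficient $1$ in the crepant pullback of $B$.

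Finally run the $K_{X_3}$-MMP. It ends with a Mori fiber space $f:Y\to Z$. It extracts no divisors, preserves the $\frac1N$-lc property, and is crepant for $B$. The last assertion of (3) holds because $b_D<1$ implies $b_D\leq1-\frac1N$.
\end{proof}

We fix this model and write
$$S=\lfloor B\rfloor,\qquad k=\bbc(Z),\qquad d=n-\dim Z.$$

\subsection{The Base as a Log Pair}
For a prime divisor $P\subset Z$, let $t_P\in[0,1]$ be the largest $t$ such that $(Y,B+tf^*P)$ is lc over the generic point of $P$. Put $m_P=\lfloor1/t_P\rfloor$, with $m_P=\infty$ if $t_P=0$, and set $R_Z=\sum(1-\frac1{m_P})P$.

\begin{lemma}\label{base}
$(Z,R_Z)$ is a limit Fano pair.
\end{lemma}

\begin{proof}
Choose a klt pair $(Y,\Delta_0)$ with $-(K_Y+\Delta_0)$ ample. For a small rational $\delta>0$ the pair with boundary $(1-\delta)B+\delta\Delta_0$ has the same two properties. Adding a general ample divisor, we obtain a klt pair $(Y,\Theta)$ with $\Theta\geq(1-\delta)B$ and $K_Y+\Theta\sim_\bbq-f^*H$, where $H$ is a small ample $\bbq$-divisor on $Z$.

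By the canonical bundle formula \cite{Amb04} there is a resolution $\mu:Z'\to Z$ with
$$-\mu^*H\sim_\bbq K_{Z'}+\Theta'+J.$$
Here $J$ is nef, $(Z',\Theta')$ is sub-klt, and the coefficient of $P$ in $\mu_*\Theta'$ is one minus the lc threshold of $f^*P$ for $(Y,\Theta)$. Since $J+\frac12\mu^*H$ is nef and big, it is $\bbq$-linearly equivalent to an effective $E$ with $(Z',\Theta'+E)$ sub-klt. Then $\Delta=\mu_*(\Theta'+E)$ is a klt boundary with $K_Z+\Delta\sim_\bbq-\frac12H$.

The coefficient of $P$ in $\Delta$ is at least one minus the threshold of $f^*P$ for $(Y,(1-\delta)B)$. As $\delta\to0$ this tends to $1-t_P\geq1-\frac1{m_P}$. So $\Delta\geq(1-\epsilon)R_Z$ for small $\delta$.
\end{proof}

The next lemma will be applied both to finite covers of $Y$ and to components of $S$.

\begin{lemma}\label{descent}
Let $h:Y'\to Z$ be a surjective morphism from a normal projective variety, and let $B'\geq0$ be a divisor on $Y'$. Assume that $(Y',B'+t_Ph^*P)$ is lc over the generic point of each $P$. Let $k'$ be the algebraic closure of $k$ in $\bbc(Y')$, and assume $[k':k]\leq a$. Then $k'/k$ has type $(R_Z,a)$. If the pullback of $\chi\in H^1(k')$ is unramified along every prime divisor of $Y'$ outside $\lfloor B'\rfloor$, then $\chi\in H^1(k',R_Z;a)$.
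\end{lemma}

\begin{proof}
There is no condition at $P$ when $t_P=0$, so let $t_P>0$. Let $P'$ be a valuation of $k'$ over $P$. The map $h$ factors through the normalization of $Z$ in $k'$, so some prime divisor $Q\subset Y'$ dominates $P'$. Its coefficient $b'_Q$ in $B'$ satisfies
$$b'_Q+t_P\,e(Q/P')\,e(P'/P)\leq1.$$
Hence $b'_Q<1$, and both ramification indices are at most $m_P$. By (R1), $e(Q/P')\partial_{P'}\chi=0$.
\end{proof}

\subsection{The Generic Fiber}
Let $F$ be the generic fiber of $f$, and let $U=F^{sm}\setminus S$. A bar denotes base change to $\bar k$. Since $\bar k\cong\bbc$ as a field, we may regard $\bar F$ as a complex variety.

By Theorem \ref{bab}, a bounded multiple of $-K_F$ is very ample and of bounded degree. The divisor $B|_F$ is numerically $-K_F$ and its nonzero coefficients are at least $\frac1N$, so its support also has bounded degree. Therefore:
\begin{itemize}
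\item[$(*)$] $(F,\Supp B|_F)$ is the fiber over a $k$-point of one of finitely many projective families of finite type, which depend only on $n$.
\end{itemize}
By generic topological triviality \cite{Ver76}, the variety $\bar F$, together with its singular locus and the components of $B|_{\bar F}$, has only a bounded number of possible homeomorphism types.

\begin{lemma}\label{fiber}
The following hold:
\begin{enumerate}
\item $\Pic\bar U$ is finitely generated, with bounded free rank and bounded torsion.
\item The group $\Lambda=\bar k[U]^*/\bar k^*$ is free of rank $s\leq d$. If $u_1,\dots,u_s$ is a basis, there are components $\bar D_1,\dots,\bar D_s$ of $S|_{\bar F}$ such that $\det(\ord_{\bar D_i}u_j)$ is nonzero and bounded.
\item $\Br\bar U\preceq d(d-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde F$ be a smooth projective model of $\bar F$. Since $\bar F$ is a klt Fano variety, $H^1(\tilde F,\mathcal O)=H^2(\tilde F,\mathcal O)=0$, so $\Pic\tilde F=H^2(\tilde F,\bbz)$. Thus the Picard groups of $\bar U$ and $\bar F^{sm}$ are finitely generated. By the Kummer sequence the kernel of $c_1$ on such a group is contained in every multiple of the group, so $c_1$ is injective. This gives (1).

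It also shows that the divisor map identifies $\Lambda$ with the kernel of the cycle class map from the free group on the components of $S|_{\bar F}$ to $H^2(\bar F^{sm},\bbz)$. Only a bounded number of sublattices arise in this way, which bounds the determinant. The map $\dlog$ embeds $\Lambda\otimes\bbc$ in the logarithmic 1-forms, so $s\leq d$ by Lemma \ref{forms}. This proves (2).

For (3) we use the exact sequence
$$0\to\bigl(H^2(\bar U,\bbz)/\Pic\bar U\bigr)\otimes\bbq/\bbz\to\Br\bar U\to\Tors H^3(\bar U,\bbz)\to0,$$
whose last term has bounded order. The weight two part of $H^2(\bar U,\bbq)$ is the image of $H^2(\tilde F,\bbq)$ for an snc compactification $\tilde F$, that is, $\Pic\bar U\otimes\bbq$. The quotient has Hodge types $(2,1)$, $(1,2)$ and $(2,2)$. So its dimension is at most $2q_2(\bar U)\leq d(d-1)$.
\end{proof}

\subsection{The Special Fibers}
A Brauer class on $Z$ can lose its ramification on $Y$ when the components of a fiber are permuted by monodromy. The following lemma controls this.

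\begin{lemma}\label{stein}
Let $t_P>0$, and let $w\subset Y$ be a prime divisor dominating $P$. Then the algebraic closure of $\bbc(P)$ in $\bbc(w)$ has bounded degree over $\bbc(P)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{ADK13}, a dominant morphism of projective varieties becomes a toroidal morphism of smooth snc pairs after birational modifications of source and target. One can arrange that the boundary of the source contains the preimage of a given proper closed subset, and that the modification is an open embedding off this boundary. Apply this to the families in $(*)$ and use Noetherian induction on the parameter spaces. We obtain a finite list, depending only on $n$, of toroidal morphisms
$$g:(V,C)\to(T,C_T)$$
of smooth projective snc pairs. For one of them there is a $k$-point of $T\setminus C_T$ whose fiber $V_k$ maps birationally to $F$, with $V_k\setminus C$ embedded as an open subset of $F\setminus\Supp B$.

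The sheaf of relative logarithmic 1-forms of $g$ is locally free of rank $d$. Cover $V$, once and for all, by finitely many open sets $V_j$. On each of them choose functions $z_1,\dots,z_d$, invertible off $C$, such that the $\dlog z_i$ form a basis of this sheaf. The map $(z,g):V_j\setminus C\to\bbg_m^d\times T$ is \'etale, so its fibers have bounded cardinality. Hence, whenever $V_j$ meets $V_k$,
\begin{equation}\label{deg}
[\bbc(Y):k(z_1,\dots,z_d)]\ \text{ is bounded.}
\end{equation}

Now shrink $Z$ around the generic point of $P$. We may assume that $Z$ and $P$ are smooth, that $P$ is principal, and that $\Theta=B+t_Pf^*P$ is an lc boundary. We may also assume that the $k$-point extends to a morphism $Z\to T$ sending $Z\setminus P$ into $T\setminus C_T$. Let $(V',C')$ be the base change of $g$ to $(Z,P)$ as a fine saturated log scheme. It is log smooth over $(Z,P)$, hence toroidal and normal \cite[Theorems 4.1 and 8.2]{Kat94}. So $V'$ is proper over $Z$ and birational to $Y$, and $C'$ contains the reduced fiber over $P$. If $\sigma$ generates $\omega_Z(P)$, then over $V_j$ the sheaf $\omega_{V'}(C')$ is generated by
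$$\theta=\dlog z_1\wedge\dots\wedge\dlog z_d\wedge\sigma.$$

Since $K_Y+\Theta\sim_\bbq0$, there is a divisor $\Theta'$ on $V'$ such that $(V',\Theta')$ is crepant to $(Y,\Theta)$. Its coefficients are at most $1$. After shrinking $Z$ again its support lies in $C'$, so $\Theta'\leq C'$. The divisor $w$ has positive coefficient in $\Theta$. Choosing $V_j$ to contain the image of the generic point of the center of $w$ on $V'$, we get
$$1+\ord_w\theta=A_{V',C'}(w)\leq A_{Y,\Theta}(w)<1.$$
The left side is an integer, so it is at most $0$.

Let $w_0$ be the restriction of $w$ to $k(z_1,\dots,z_d)$. It is divisorial, and
$$1+\ord_w\theta=e(w/w_0)(1+\ord_{w_0}\theta).$$
But $\theta$ also generates the log canonical sheaf of the snc pair formed by $(\bbp^1)^d\times Z$, the toric boundary, and the fiber over $P$. Thus $w_0$ is an lc place of that pair. It is therefore a monomial valuation along a stratum over $P$, and $\bbc(w_0)$ is purely transcendental over $\bbc(P)$. The degree in the lemma is then at most $[\bbc(w):\bbc(w_0)]$, which is bounded by \eqref{deg}.
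\end{proof}

\subsection{Residues along the Boundary}
Let $D$ be a component of $S$, with normalization $D^\nu$. The different $B_D\geq0$ is defined by $K_{D^\nu}+B_D=(K_Y+B)|_{D^\nu}$. The divisor $NB_D$ is integral, since $N(K_Y+B)$ is Cartier.

\begin{lemma}\label{second}
Suppose $\alpha\in\Br\bbc(Y)$ is unramified along all prime divisors of $Y$ outside $S$. Then $N!\,\partial_D\alpha$ is unramified along all prime divisors of $D^\nu$ outside $\lfloor B_D\rfloor$.
\end{lemma}

\begin{proof}
Let $Q$ be such a divisor, and let $y\in Y$ be the image of its generic point. We use the classification of lc surface pairs with reduced boundary \cite[Section 3.3]{Kol13}. As $Q$ has coefficient less than $1$, the pair $(Y,B)$ is plt at $y$. Moreover $D$ is regular at $y$ and is the only component of $S$ there. If $m$ is the Cartier index of $D$ at $y$, the coefficient of $Q$ is at least $1-\frac1m$. Hence $m\leq N$.

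Take the cyclic cover of degree $m$ near $y$ that makes $D$ Cartier. It is \'etale in codimension one, and both the cover and the preimage $\tilde D$ of $D$ are regular over $y$. There $\alpha$ is ramified only along $\tilde D$. By (R1) and (R2) the pullback of $\partial_D\alpha$ to $\tilde D$ is unramified over $Q$. The ramification index of $\tilde D\to D$ is at most $m$, so $N!$ kills $\partial_Q\partial_D\alpha$.
\end{proof}

\section{The Bound for the Brauer Group}

\subsection{Cyclic Covers}
We first bound characters. The normalization of $X$ in $K'$ below need not be rationally connected; it may be an elliptic curve, for example. So the Jordan property does not apply to it directly.

\begin{proposition}\label{char}
If $(X,R)$ is a limit Fano pair of dimension $n$ and $K'/K$ has type $(R,a)$, then $H^1(K',R;a)\preceq2n$.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Take $f:Y\to Z$ from Proposition \ref{model}. Let $\pi:Y'\to Y$ be the normalization in $K'$, and write $K_{Y'}+B'=\pi^*(K_Y+B)$. A divisor $D'$ over $D$ has coefficient $1-e(D'/D)(1-b_D)$ in $B'$. By Proposition \ref{model}(3), $B'$ is effective and $\lfloor B'\rfloor=\pi^{-1}(S)$. For the same reason, the classes in
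$$G=(aN)!\cdot H^1(K',R;a)$$
are unramified outside $\lfloor B'\rfloor$. Finite crepant pullback preserves the lc property, so Lemma \ref{descent} applies to $(Y',B')$.

Let $F'$ be a connected component of the geometric generic fiber of $Y'\to Z$, and put $U'=(F')^{sm}\setminus\lfloor B'\rfloor$. Restriction gives a map
$$G\to H^1(U',\bbq/\bbz)=\Hom(H_1(U',\bbz),\bbq/\bbz).$$
The cover $F'\to\bar F$ has degree at most $a$ and is \'etale over $F^\circ=\bar F^{sm}\setminus\Supp B$. It corresponds to a subgroup of index at most $a$ in the finitely generated group $\pi_1(F^\circ)$. The group $H_1(U',\bbz)$ is the Abelianization of this subgroup modulo the meridians of the divisors lying over the components of $B-S$. By the topological finiteness following $(*)$, there is a bounded number of possibilities for it. So its torsion is bounded. By Lemma \ref{forms} we have $b_1(U')\leq2d$. Thus the image of $G$ is $\preceq2d$.

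By (R3) the kernel lies in $H^1(k')$, where $k'$ is the algebraic closure of $k$ in $K'$. By Lemma \ref{descent} it lies in $H^1(k',R_Z;a)$, which is $\preceq2(n-d)$ by Lemma \ref{base} and induction.
\end{proof}

\subsection{The Induction}
The following result contains Theorem \ref{brauer}, since $\Br(X,R)\subset\Br(X,R;1)$.

\begin{theorem}\label{limit}
If $(X,R)$ is a limit Fano pair of dimension $n$, then $\Br(X,R;a)\preceq n(n-1)$.
\end{theorem}

\begin{proof}
We use induction on $n$, for all $a$ at once; the case $n=0$ is trivial. Take $f:Y\to Z$ from Proposition \ref{model}. Let $G\subset\Br\bbc(Y)$ be the group of classes unramified along all prime divisors of $Y$ outside $S$. By Proposition \ref{model}(3), $(aN)!\cdot\Br(X,R;a)\subset G$, so it suffices to bound $G$. By (R2), $G\subset\Br U$. We construct a filtration $G_0\subset G_1\subset G$.

\smallskip
\emph{The fiber.} Let $G_1$ be the kernel of $G\to\Br\bar U$. Lemma \ref{fiber}(3) gives
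\begin{equation}\label{one}
G/G_1\preceq d(d-1).
\end{equation}

\emph{The horizontal residues.} Let $D$ be a component of $S$ that dominates $Z$, and let $k_D$ be the algebraic closure of $k$ in $\bbc(D)$. The degree $[k_D:k]$ is the number of components of $D|_{\bar F}$, so it is at most some bounded $a'$. For $\alpha\in G_1$ the residue $\partial_D\alpha$ vanishes over $\bar k$. By (R3) it lies in $H^1(k_D)$. By adjunction, $(D^\nu,B_D)$ satisfies the hypothesis of Lemma \ref{descent}. Together with Lemma \ref{second} this shows that $k_D/k$ has type $(R_Z,a')$, and that
$$N!\cdot\partial_DG_1\subset H^1(k_D,R_Z;a').$$
So $\partial_DG_1\preceq2(n-d)$ by Lemma \ref{base} and Proposition \ref{char}.

Let $D_1,\dots,D_s$ be the components of $S$ under the divisors $\bar D_1,\dots,\bar D_s$ of Lemma \ref{fiber}(2). Let $G_0\subset G_1$ be the common kernel of the $\partial_{D_i}$. Since $s\leq d$,
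\begin{equation}\label{two}
G_1/G_0\preceq2d(n-d).
\end{equation}

\emph{Descent to the base.} We claim that a bounded multiple of $G_0$ lies in $f^*\Br k$. Let $k'/k$ be an extension of bounded degree over which all components of $S|_{\bar F}$ are defined. Its absolute Galois group acts trivially on $\Lambda$. By Hilbert's Theorem 90 we may take the basis $u_1,\dots,u_s$ to consist of units on $U_{k'}$. Then $\bar k[U]^*=\bar k^*\times\bbz^s$ as a Galois module. The Hochschild--Serre spectral sequence \cite[Section 4.3]{CTS21} gives an exact sequence
$$\Br k'\oplus H^1(k')^{s}\to\ker(\Br U_{k'}\to\Br\bar U)\to H^1(k',\Pic\bar U),$$
where the $j$th copy of $H^1(k')$ maps by $\chi\mapsto(\chi,u_j)$.

The last group is killed by a bounded integer. Indeed, by Lemma \ref{fiber}(1) the torsion of $\Pic\bar U$ is bounded. The Galois group acts on the free quotient through a finite group of integer matrices of bounded size, and the order of such a group is bounded by Minkowski's theorem. So there is a bounded $c_1$ such that every $\alpha\in G_0$ satisfies
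$$c_1\alpha_{k'}=\beta+\sum_j(\chi_j,u_j),\qquad\beta\in\Br k',\quad\chi_j\in H^1(k').$$
Each $\bar D_i$ is defined and geometrically irreducible over $k'$. Taking residues along it and using (R3), we get $\sum_j\ord_{\bar D_i}(u_j)\chi_j=0$ for $i=1,\dots,s$. So the determinant $c_2$ of Lemma \ref{fiber}(2) kills every $\chi_j$, and $c_1c_2\alpha_{k'}=c_2\beta$. Applying corestriction, we find $[k':k]c_1c_2\alpha\in f^*\Br k$. This proves the claim.

\smallskip
\emph{The base.} Suppose $\beta\in\Br k$ and $f^*\beta\in G$. Let $t_P>0$, and let $w\subset Y$ be a prime divisor dominating $P$. From $b_w+t_Pe(w/P)\leq1$ we see that $w\not\subset S$ and $e(w/P)\leq m_P$. By (R1), the class $e(w/P)\partial_P\beta$ vanishes in $H^1(\bbc(w))$. By (R3) and Lemma \ref{stein}, the order of $\partial_P\beta$ is at most $a''m_P$ for a bounded $a''$. Hence $\beta\in\Br(Z,R_Z;a'')$. Lemma \ref{base} and induction now give
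\begin{equation}\label{three}
G_0\preceq(n-d)(n-d-1).
\end{equation}

The right sides of \eqref{one}, \eqref{two} and \eqref{three} add up to $n(n-1)$.
\end{proof}

\begin{example}\label{toric}
Let $X=\bbp^n$, and let $R$ be $1-\frac1m$ times the sum of the coordinate hyperplanes. This is a klt pair with $-(K_X+R)$ ample. The symbols $(x_i/x_0,x_j/x_0)$ of order $m$, for $1\leq i<j\leq n$, lie in $\Br(X,R)$. Their double residues show that they generate $\bbz_m^{n(n-1)/2}$. As $m$ is arbitrary, the number of generators in Theorem \ref{brauer} is optimal up to a factor of $2$.
\end{example}

\section{The Topology of Sasaki-Einstein Manifolds}

\subsection{From the Cone to the Quotient}
We now prove Theorem \ref{main}. By the transverse Calabi--Yau theorem we may assume that the Sasakian structure on $M$ has positive transverse Ricci curvature. This condition is open, and every Sasakian structure on a compact manifold is a smooth limit of quasi-regular ones \cite[Chapter 7]{BG08}. So we may assume that the structure is quasi-regular.

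The cone over $M$ without its vertex is then a smooth algebraic variety $W$, homotopy equivalent to $M$. It is a Seifert $\bbc^*$-bundle over a projective variety $X$ of dimension $n$ \cite{Kol05}. If $R=\sum(1-\frac1{m_D})D$ is the branch divisor, then $(X,R)$ is klt and $-(K_X+R)$ is ample. Over each prime divisor $D\subset X$ there lies one prime divisor $D_W\subset W$, and $e(D_W/D)=m_D$. The fibers of $D_W\to D$ are single orbits, so $\bbc(D)$ is algebraically closed in $\bbc(D_W)$.

We have $\Tors H_2(M,\bbz)\cong\Tors H^3(W,\bbz)$, and by the Kummer sequence this group is a quotient of $\Br W$. It is therefore enough to bound $\Br W$.

The generic fiber of $W\to X$ is $\bbg_m$ over $K=\bbc(X)$, with a coordinate $t$ of weight one. So each $\alpha\in\Br W$ can be written uniquely as
$$\alpha=\alpha_0+(\chi,t),\qquad\alpha_0\in\Br K,\quad\chi\in H^1(K).$$
Let $\rho$ and $pr$ be the action and the projection $\bbg_m\times W\to W$, and let $\lambda$ be the coordinate on $\bbg_m$. Then
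$$(\chi,\lambda)=\rho^*\alpha-pr^*\alpha\in\Br(\bbg_m\times W).$$
Take the residue along $\{\lambda=0\}\times W$. By (R2), the pullback of $\chi$ lies in
$$H^1(W,\bbq/\bbz)=\Hom(H_1(M,\bbz),\bbq/\bbz).$$
If $H_1(M,\bbz)=0$, then $\chi=0$ by (R3). In general (R1) gives $m_D\partial_D\chi=0$ for all $D$. So the image of $\alpha\mapsto\chi$ lies in $H^1(K,R;1)$, which is $\preceq2n$ by Proposition \ref{char}.

If $\chi=0$, then $\alpha=\alpha_0$ is unramified along every $D_W$. By (R1) and (R3), $m_D\partial_D\alpha_0=0$. Thus the kernel of $\alpha\mapsto\chi$ lies in $\Br(X,R)$, which is $\preceq n(n-1)$ by Theorem \ref{brauer}. We conclude that $\Br W\preceq n(n-1)$ when $H_1(M,\bbz)=0$, and that $\Br W\preceq n(n+1)$ in general. This proves Theorem \ref{main}. \qed

\subsection{Joins in General Dimension}
Let $n\geq3$. Let $M_1$ be a simply connected quasi-regular Sasaki 5-manifold of order $\upsilon$, that is, $\upsilon$ is the least common multiple of the orders of its isotropy groups. Let the circle act on $M_1\times S^{2n-3}$ with speed $l_2$ along the first Reeb field and speed $-l_1$ along the second. If $\gcd(l_1,l_2\upsilon)=1$ the action is free, and the quotient
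$$M=M_1\star_{l_1,l_2}S^{2n-3}$$
is a Sasaki manifold of dimension $2n+1$ \cite{BGO07}. The homotopy sequence of the circle bundle shows that $M$ is simply connected and that
\begin{equation}\label{join}
H_2(M,\bbz)\cong H_2(M_1,\bbz)\oplus\bbz.
\end{equation}
If $M_1$ is SE with Fano index $I$, and $l_1/l_2=I/(n-1)$, then $M$ admits an SE metric \cite{BG00}. For the link of a weighted homogeneous polynomial, $I$ is the sum of the weights minus the degree.

For relatively prime $m,\ell\geq2$, let $L(m,\ell)$ be the link of
$$z^m+x_0^\ell+x_1^\ell+x_2^\ell=0.$$
The weights are $(\ell,m,m,m)$ and the degree is $m\ell$. This link is simply connected of order $m$, and its quotient is $\bbp^2$ branched to order $m$ along a smooth curve of degree $\ell$. By \cite[Theorem 5.7]{Kol05},
$$H_2(L(m,\ell),\bbz)=\bbz_m^{(\ell-1)(\ell-2)}.$$

\begin{proof}[Proof of Corollary \ref{nonex}]
Let $\ell=n+2$, and let $p$ be a prime greater than both $c(n)$ and $\ell$. Take $M_1=L(p,\ell)$ and $l_1=1$, and choose $l_2\in\{1,2\}$ with $l_2\equiv n-1\bmod2$. By \eqref{join}, $\Tors H_2(M,\bbz)=\bbz_p^{n(n+1)}$. Theorem \ref{main} shows that $M$ has no positive Sasakian structure.

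The normal bundle of $M_1$ in $S^7$ is equivariantly trivial of weight $p\ell$. So if $x$ is the Euler class of $M_1\times S^{2n-3}\to M$, then
$$w_2(M)=\bigl(l_2(3p+\ell-p\ell)-(n-1)\bigr)x\bmod2.$$
Since $3p+\ell-p\ell$ is odd, $M$ is spin. The group $SU(n-1)$ acts nontrivially on $M$, so $M$ has a metric of positive scalar curvature by the theorem of Lawson and Yau \cite{LY74}. Different primes $p$ give different homotopy types.
\end{proof}

For the existence statements we use the following result \cite[Theorem 1.4]{LST22}. If $r\geq3$ and $2\leq a_0\leq\dots\leq a_r$, then the link of $\sum z_i^{a_i}$ is SE whenever
\begin{equation}\label{BP}
1<\sum_{i=0}^r\frac1{a_i}<1+\frac r{a_r}.
\end{equation}

\begin{example}\label{ex1}
Let $m\geq4$ be prime to $3$. By \eqref{BP} the link $L(m,3)$ is SE. It has index $3$ and order $m$. So the SE join with $S^{2n-3}$ has $l_1\in\{1,3\}$ and is smooth. By \eqref{join} it has $\Tors H_2=\bbz_m^2$.
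\end{example}

\begin{example}\label{ex2}
Jeong, Kim, Park and Won \cite{JKPW23} proved that for $g\geq2$ a link with weights $(2,4,4g,4g+1)$ and degree $8g+4$ is SE, with $H_2=\bbz^2\oplus\bbz_2^{2g}$. Its index is $3$. If $g\equiv1\bmod3$, no weight is divisible by $3$, so the SE join with $S^{2n-3}$ is again smooth. It has $\Tors H_2=\bbz_2^{2g}$.
\end{example}

\subsection{An Example in Dimension $7$}

\begin{example}\label{ex3}
Let $p$ be a prime, and let $M^7$ be the Brieskorn link with exponents $(2,2,p,p+1,p+1)$. It is 2-connected, and it is SE by \eqref{BP}. Its group $H_3$ is the cokernel of the identity minus the monodromy on the Milnor lattice \cite{Mil68}. Let $\Gamma$ be the Milnor lattice of $x^{p+1}+y^{p+1}$, with monodromy $h$. Then $h^{p+1}=1$, and the fixed part of $h$ has rank $p$. The Thom--Sebastiani formula gives
$$H_3(M,\bbz)\cong\Gamma/(1+h+\dots+h^{p-1})\Gamma.$$
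The operator in parentheses acts as $p$ on the fixed part, and as $-h^p$ on the other eigenspaces. So the cokernel has order $p^p$. After localizing at $p$ the fixed part is a direct summand of $\Gamma$ as a module over $h$. Hence $H_3(M,\bbz)=\bbz_p^p$.
\end{example}

Examples \ref{ex1}, \ref{ex2} and \ref{ex3} prove Proposition \ref{exist}.

\begin{remark}
The orbifolds of Example \ref{toric} have non-cyclic isotropy groups when $n\geq2$, so they are not quotients of Sasaki manifolds. The proof of Theorem \ref{main} does not use that the isotropy groups of $M\to X$ are cyclic. It would be interesting to know whether this property lowers the number of generators to $2$ in every dimension, as Example \ref{ex1} would allow.
\end{remark}

\end{document}
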